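\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\bFS}{\beta_{\mathrm{FS}}}
\allowdisplaybreaks

\begin{document}

\title[The symmetry threshold in every order]{The symmetry threshold for Caffarelli-Kohn-Nirenberg type inequalities of every order and every exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cL=-|x|^{-\beta}\mathrm{div}(|x|^\alpha\nabla\,\cdot\,)$ and $M=\frac{2(N+\beta)}{2+\beta-\alpha}$. For every real order $0<\sigma<M$ and every $1<p<M/\sigma$ we study the inequality
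\[
\int_{\R^N}|x|^\beta|\cL^{\sigma/2}u|^p\dd x\ge \cS\Big(\int_{\R^N}|x|^\beta|u|^q\dd x\Big)^{p/q},\qquad q=\frac{Mp}{M-\sigma p}.
\]
For $\sigma=p=2$, Deng and Tian proved symmetry breaking above the curve $\bFS(\alpha)=-N+\sqrt{N^2+\alpha^2+2(N-2)\alpha}$. We show that this curve is the exact threshold for all $\sigma$ and $p$. On and below it, extremal functions exist and, unless $\alpha=\beta=0$, all are radial; for $p=2$ they and $\cS$ are explicit. Above it, extremal functions exist and are axially symmetric but not radial, except on the ray $(N-2)\beta=N\alpha$, where $\cS$ is the Euclidean constant and is not attained.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Throughout the paper we assume
\begin{equation}\label{H1}
N\ge2,\qquad \alpha>2-N,\qquad \beta>\alpha-2,\qquad (N-2)\beta\le N\alpha,
\end{equation}
and we put
\[
a=\frac{2+\beta-\alpha}{2},\qquad M=\frac{N+\beta}{a},\qquad \bFS(\alpha)=-N+\sqrt{N^2+\alpha^2+2(N-2)\alpha}.
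\]
For $N\geq2$, condition \eqref{H1} says exactly that $a>0$, $M\ge N$ and $M>2$.

The first-order Caffarelli-Kohn-Nirenberg (CKN) inequality \cite{CKN} bounds the norm of $u$ in $L^{2M/(M-2)}(|x|^\beta\mathrm dx)$ by $(\int|x|^\alpha|\nabla u|^2\dd x)^{1/2}$. Catrina and Wang \cite{CW} determined when it has extremal functions. Felli and Schneider \cite{FS} proved that these are not radial if $\beta>\bFS(\alpha)$, and Dolbeault, Esteban and Loss \cite{DEL} proved symmetry in the remaining range.

Inequalities of higher order go back to Lin \cite{Lin}. For $N\ge5$, Deng and Tian \cite{DT} introduced the second-order inequality
\begin{equation}\label{DTineq}
\int_{\R^N}|x|^{-\beta}|\mathrm{div}(|x|^\alpha\nabla u)|^2\dd x\ge\cS\Big(\int_{\R^N}|x|^\beta|u|^{\frac{2M}{M-4}}\dd x\Big)^{\frac{M-4}{M}},
\end{equation}
and found the same curve again.

\medskip
\noindent\textbf{Theorem A.} \cite{DT} \emph{If $N\ge5$, $\alpha>0$ and $\bFS(\alpha)<\beta<\frac{N}{N-2}\alpha$, then the best constant in \eqref{DTineq} is smaller than the best constant for radial functions.}
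\medskip

They conjectured symmetry for $\beta\le\bFS(\alpha)$ and proved it in some cases \cite{DT,DT2}. The conjecture is settled in the recent preprint \cite{Second}. For the first-order inequality with an $L^p$ norm of the gradient, symmetry breaking above the curve is due to Caldiroli and Musina \cite{CM}. Symmetry on and below it is due to McGillivray \cite{Mc} for $N=2$ and to Fan, Li and Zhang \cite{FLZ} for $N\ge3$; both proofs go through a weighted isoperimetric inequality conjectured in \cite{ABCMP}.

These results concern order one, or order two with $p=2$. In each of them the curve comes from linearizing at an explicit radial extremal. We show that the curve depends neither on the order nor on the exponent, although in general no formula for the radial extremals is known.

\subsection{Problem setup and main results}
Let $\Omega=\R^N\setminus\{0\}$ and $\mathrm d\mu=|x|^\beta\mathrm dx$. Functions are real valued, and $\|\cdot\|_p$ and $\langle\cdot,\cdot\rangle$ refer to $\mu$. Let $\cL$ be the Friedrichs extension in $L^2(\mu)$ of $-|x|^{-\beta}\mathrm{div}(|x|^\alpha\nabla\,\cdot\,)$ on $C_0^\infty(\Omega)$. Its quadratic form is $\|Du\|_2^2$, where $Du=|x|^{(\alpha-\beta)/2}\nabla u$. Let
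\begin{equation}\label{H2}
0<\sigma<M,\qquad 1<p<\frac M\sigma,\qquad q=\frac{Mp}{M-\sigma p},
\end{equation}
and set
\[
P_t=e^{-t\cL},\qquad \cI_\sigma=\cL^{-\sigma/2}=\frac1{\Gamma(\sigma/2)}\int_0^\infty t^{\frac\sigma2-1}P_t\dd t .
\]
We consider
\begin{equation}\label{main}
\int_{\R^N}|x|^\beta|\cL^{\sigma/2}u|^p\dd x\ge\cS\Big(\int_{\R^N}|x|^\beta|u|^q\dd x\Big)^{p/q},
\end{equation}
where $u=\cI_\sigma f$ with $f\in L^p(\mu)$, and $\cL^{\sigma/2}u$ stands for $f$. We denote by $\cS$ the best constant and by $\cS_r$ the best constant for radial functions. The case $\sigma=p=2$ is \eqref{DTineq}; see Remark \ref{space}.

Put $a_*=\sqrt{(N-1)/(M-1)}$. Since $4a^2(M-1)=(N+\beta)^2-(N-2+\alpha)^2$,
\begin{equation}\label{FS}
\beta\le\bFS(\alpha)\iff a\le a_*\iff \frac{N-1}{a^2}\ge M-1 .
\end{equation}
These conditions always hold when $\alpha\le0$.

\begin{theorem}\label{T1}
Assume \eqref{H1} and \eqref{H2}. Then $\cS\ge\min\{1,a_*/a\}^{\sigma p}\,\cS_r>0$.
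\end{theorem}

\begin{theorem}\label{T2}
Assume \eqref{H1} and \eqref{H2}. Then $\cS_r$ is attained, and its extremal functions are, up to sign, positive, bounded and strictly decreasing in $|x|$. If $p=2$, they are exactly the functions
\begin{equation}\label{bubble}
C\big(c+|x|^{2+\beta-\alpha}\big)^{-\frac{M-2\sigma}{2}},\qquad C\ne0,\ c>0,
\end{equation}
and, with $\omega=|\mathbb S^{N-1}|$,
\begin{equation}\label{const}
\cS_r=4^\sigma\,\frac{\Gamma(\frac M2+\sigma)}{\Gamma(\frac M2-\sigma)}\bigg(\frac{a^{M-1}\omega\,\Gamma(\frac M2)^2}{2\Gamma(M)}\bigg)^{\frac{2\sigma}M}.
\end{equation}
\end{theorem}

Our main result covers the whole range \eqref{H1}.

\begin{theorem}\label{T3}
Assume \eqref{H1} and \eqref{H2}.
\begin{itemize}
\item[(i)] If $\beta\le\bFS(\alpha)$, then $\cS=\cS_r$ and $\cS$ is attained. Unless $\alpha=\beta=0$, every extremal function is radial.
\item[(ii)] If $\beta>\bFS(\alpha)$ and $(N-2)\beta<N\alpha$, then $\cS<\cS_r$ and $\cS$ is attained. Every extremal function is nonradial, and is invariant under all orthogonal maps that fix a certain nonzero vector.
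\item[(iii)] If $\beta>\bFS(\alpha)$ and $(N-2)\beta=N\alpha$, then $\cS=\cS_0<\cS_r$, where $\cS_0$ is the best constant for $\alpha=\beta=0$. In this case $\cS$ is not attained.
\end{itemize}
\end{theorem}

In particular, for $p=2$ and $\beta\le\bFS(\alpha)$, formula \eqref{const} is the sharp constant among all functions, in every real order.

When $p\ne2$, a derivative of odd order $2m+1$ is more often measured by $\|D\cL^mu\|_p$. For $\sigma>1$ we therefore also consider
\begin{equation}\label{grad}
\|D\cL^{\frac{\sigma-1}2}u\|_p^p\ge\cS'\,\|u\|_q^p .
\end{equation}
Here $u=\cI_{\sigma-1}w$, where $w=\cL^{(\sigma-1)/2}u\in W^{1,1}_{\rm loc}(\Omega)$ satisfies $|Dw|\in L^p(\mu)$ and $\mu(|w|>\tau)<\infty$ for all $\tau>0$. Let $\cS'$ and $\cS'_r$ be the best constants for all and for radial functions.

\begin{theorem}\label{T4}
Assume \eqref{H1}, \eqref{H2} and $\sigma>1$. Then $\cS'>0$, and $\cS'=\cS_r'$ if and only if $\beta\le\bFS(\alpha)$. In that case $\cS'$ is attained and, unless $\alpha=\beta=0$, only by radial functions.
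\end{theorem}

\begin{remark}
For symmetry, the geometric input is the isoperimetric theorem of \cite{FLZ,Mc}, quoted below as Theorem B. We turn it into a Riesz rearrangement inequality for $\cI_\sigma$ by the comparison method of Talenti and Bandle \cite{Ta,Ba,ATL}, and we determine the cases of equality. For symmetry breaking we use, as in \cite{FS,CM,DT}, the radial derivative times a first spherical harmonic. The point is that, for every $\sigma$, differentiation intertwines the radial part of $\cI_\sigma$ with its part of angular eigenvalue $M-1$. The first positive angular eigenvalue of $\cL$ is $(N-1)/a^2$, and comparing the two numbers gives \eqref{FS}.
\end{remark}

\begin{remark}
Our results concern extremal functions. We do not classify all positive solutions of the Euler-Lagrange equations, as \cite{DEL} does in order one, and we do not prove uniqueness of radial extremals for $p\ne2$. Also, \eqref{main} uses powers of $\cL$, so it differs from the inequalities of \cite{Lin} and from the fractional inequality of \cite{ADG}. For integer $M$, formulas \eqref{bubble} and \eqref{const} follow from Lieb's theorem \cite{Lieb}.
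\end{remark}

\subsection{Structure of this paper}
Section \ref{S2} contains the rearrangement inequality and the proof of Theorem \ref{T1}. Radial extremals are studied in Section \ref{S3}. Parts (ii) and (iii) of Theorem \ref{T3} are proved in Section \ref{S4}. Part (i) and Theorem \ref{T4} are proved in Section \ref{S5}.

\section{The (CKN) type inequality of arbitrary order}\label{S2}

We use the coordinates $s=|x|^a/a$ and $\theta=x/|x|$, in which
\begin{gather*}
\mathrm d\mu=a^{M-1}s^{M-1}\dd s\dd\theta,\qquad |Du|^2=u_s^2+\frac{|\nabla_\theta u|^2}{a^2s^2},\\
\cL=-\partial_s^2-\frac{M-1}s\partial_s-\frac{\Delta_\theta}{a^2s^2}.
\end{gather*}
Radial functions are regarded as functions of $s$, and $B_r=\{s<r\}$. The semigroup $P_t$ is symmetric and sub-Markovian. Its kernel is smooth and positive, since $\Omega$ is connected.

Let $\cK$ be the norm of $\cI_\sigma:L^p(\mu)\to L^q(\mu)$, and $\cK_r$ its norm on radial functions. Then $\cS=\cK^{-p}$ and $\cS_r=\cK_r^{-p}$. For fixed $N$ and $M$, the radial problem depends on $a$ only through the constant factor in $\mu$. Hence
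\begin{equation}\label{scale}
a^{\sigma(M-1)/M}\cK_r\ \text{ does not depend on }a .
\end{equation}

\subsection{The radial kernels}
Suppose $-\Delta_\theta\Psi=a^2\lambda\Psi$. Separation of variables (cf.\ \cite{Ch}) gives $P_t(\varphi\Psi)=\Psi\int_0^\infty h^\lambda_t(s,r)\varphi(r)r^{M-1}\dd r$, with the Bessel heat kernel
\[
h_t^\lambda(s,r)=(2t)^{-\frac M2}e^{-\frac{s^2+r^2}{4t}}z^{-\nu}I_{\sqrt{\nu^2+\lambda}}(z),\qquad z=\frac{sr}{2t},\quad \nu=\frac M2-1 .
\]
For every $\lambda\ge0$ define
\[
k_\lambda=\frac1{\Gamma(\sigma/2)}\int_0^\infty t^{\frac\sigma2-1}h^\lambda_t\dd t,\qquad K_\lambda\varphi(s)=\int_0^\infty k_\lambda(s,r)\varphi(r)r^{M-1}\dd r .
\]
Thus $\cI_\sigma(\varphi\Psi)=\Psi K_\lambda\varphi$ for $\Psi$ as above. We also set
\[
\cM_\sigma\varphi(s)=\int_0^\infty\max\{s,r\}^{\sigma-M}\varphi(r)r^{M-1}\dd r,\qquad \eta(\xi)=|\xi|^{\gamma-1}\mathbf 1_{\{|\xi|<1\}},
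\]
where $\gamma$ is fixed with $\sigma/M<\gamma<\min\{\sigma,1\}$.

\begin{lemma}\label{kernel}
\emph{(a)} The kernel $k_\lambda$ is positive, symmetric and homogeneous of degree $\sigma-M$. For $s\ne r$ it is finite and strictly decreasing in $\lambda$. Moreover,
\begin{equation}\label{kb}
c\le\frac{k_0(s,r)}{\max\{s,r\}^{\sigma-M}}\le C\Big(1+\eta\big(\ln\tfrac sr\big)\Big),\qquad k_{M-1}(s,r)\le C\,\frac rs\,k_0(s,r).
\end{equation}
\emph{(b)} Let $\varphi\ge0$ be nonincreasing with $\varphi(\infty)=0$. Then
\begin{equation}\label{inter}
K_0\varphi(s)=\int_s^\infty\!\!\int_0^\infty k_{M-1}(\rho,r)\,r^{M-1}\,|\mathrm d\varphi|(r)\dd\rho,
\end{equation}
and the same formula holds with $P_t$ and $h_t^{M-1}$ in place of $K_0$ and $k_{M-1}$. Also,
\begin{equation}\label{mono}
s^\sigma\varphi(s/e)\le C\cM_\sigma\varphi(s),\qquad c\,\cM_\sigma\varphi\le K_0\varphi\le C\cM_\sigma\varphi .
\end{equation}
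\end{lemma}

\begin{proof}
(a) For $z>0$, the function $I_\nu(z)$ is positive and strictly decreasing in $\nu>0$ \cite[\S10.37]{DLMF}. So only \eqref{kb} needs proof. We have $\sqrt{\nu^2+M-1}=\nu+1$ and $(z^{-\nu}I_\nu)'=z^{-\nu}I_{\nu+1}$. Poisson's formula $z^{-\nu}I_\nu(z)=c\int_0^\pi e^{z\cos\vartheta}\sin^{2\nu}\vartheta\dd\vartheta$ therefore gives
\[
k_0(s,r)=c\int_0^\pi(s^2+r^2-2sr\cos\vartheta)^{\frac{\sigma-M}2}\sin^{M-2}\vartheta\dd\vartheta,
\]
and the same expression with an extra factor $\cos\vartheta$ for $k_{M-1}$.

Take $s=1$. The bounds for $k_0$ are clear, except for the upper bound when $|\ln r|<1$. There the integrand is at most $C(|1-r|+\vartheta)^{\gamma-2}$, which suffices. Finally, $k_{M-1}\le k_0$, and $k_{M-1}(1,r)$ is smooth near $r=0$ and vanishes at $0$. This gives the last bound.

(b) The identity above and $(z^{\nu+1}I_{\nu+1})'=z^{\nu+1}I_\nu$ yield
\[
r^{M-1}\partial_sh^0_t=-\partial_r\big(r^{M-1}h_t^{M-1}\big).
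\]
Hence $P_t\mathbf 1_{B_r}(s)=r^{M-1}\int_s^\infty h_t^{M-1}(\rho,r)\dd\rho$. Integrating against $|\mathrm d\varphi|(r)$, and then in $t$, gives both versions of \eqref{inter}. The first inequality in \eqref{mono} follows by restricting the integral defining $\cM_\sigma\varphi$ to $r<s/e$. It bounds the contribution of $\eta$ in \eqref{kb}, and the rest of \eqref{mono} follows.
\end{proof}

\subsection{Isoperimetric inequalities}
Let $\Per(E)=\int_{\Omega\cap\partial^*E}|x|^{(\alpha+\beta)/2}\dd\mathcal H^{N-1}$ be the perimeter associated with $\int|Du|\dd\mu$. A centered ball of measure $m$ has perimeter
\[
J(m)=(a^{M-1}\omega)^{1/M}(Mm)^{(M-1)/M}.
\]

\noindent\textbf{Theorem B.} (\cite[Theorem 1.2]{FLZ} for $N\ge3$; \cite[Theorem 1.1]{Mc} for $N=2$.) \emph{Let $M>N$ and $a\le a_*$. If $0<\mu(E)<\infty$, then $\Per(E)\ge J(\mu(E))$. Equality holds only for centered balls, up to null sets.}
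\medskip

The three cases of Theorem \ref{T3} are: (i) $a\le a_*$; (ii) $a>a_*$ and $M>N$; (iii) $a>1$ and $M=N$. We put
\[
\kappa=1\ \text{ in (i)},\qquad \kappa=a_*/a\ \text{ in (ii)},\qquad \kappa=a^{-(N-1)/N}\ \text{ in (iii)}.
\]

\begin{lemma}\label{iso}
If $0<\mu(E)<\infty$, then $\Per(E)\ge\kappa J(\mu(E))$. In case \emph{(i)} with $(\alpha,\beta)\ne(0,0)$, equality holds only for centered balls. In case \emph{(iii)} it never holds.
\end{lemma}

In case (iii) the space is a nonpositively curved cone and the inequality is of Cartan-Hadamard type; compare \cite{CH}. We give a direct proof.

\begin{proof}
Fix $M$ and a set in the coordinates $(s,\theta)$. Then $a^{1-M}\mu(E)$ and $a^{1-M}J(\mu(E))$ do not depend on $a$. The quantity $a^{1-M}\Per(E)$ is nonincreasing in $a$, while $a^{2-M}\Per(E)$ is nondecreasing. So case (ii) follows from Theorem B at $a=a_*$.

Case (i) is Theorem B if $M>N$. If $M=N$, it follows by monotonicity from the Euclidean inequality, which is the case $a=1$. Equality with $a<1$ then requires a Euclidean ball in the variable $s\theta$ whose normal is radial, hence a centered ball.

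Consider case (iii), and let $d=N-1\ge2$. Now $\mu$ and $\Per$ are the volume and perimeter of the cone over the round $d$-sphere of radius $a$, and $J_0=\kappa J$ is the isoperimetric profile of $\R^N$. We may assume $\Per(E)<\infty$. Let $A(s)$ be the volume, in that sphere, of the slice $\{\theta:(s,\theta)\in E\}$. Let $i_a(A)$ be the boundary area of a cap of volume $A$ in it.

The perimeter inequality for spherical symmetrization holds over every Borel set of radii \cite[Theorem 1.1]{CPS}, hence also with a radial weight. It gives $A\in BV_{\rm loc}(0,\infty)$ and
\[
\Per(E)\ge\mathcal P_a(A):=\int_0^\infty s^d\sqrt{A'^2+s^{-2}i_a(A)^2}\dd s+\int_0^\infty s^d\,|\mathrm d^{\rm sing}A| ,
\]
where $\mathcal P_a(A)$ is the perimeter of the set whose slices are concentric caps. As $\int s^dA\dd s$ and $\int s^d|\mathrm dA|$ are finite, $A(\infty)=0$. Also $i_a(A)=a^{d-1}i_1(A/a^d)>i_1(A)$ for $0<A\le\omega$, because $i_1(A)A^{-(d-1)/d}$ is strictly decreasing. So if $A\le\omega$ a.e., the Euclidean inequality gives $\Per(E)>\mathcal P_1(A)\ge J_0(\mu(E))$.

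Otherwise let $s_0=\operatorname{ess\,sup}\{s:A(s)>\omega\}\in(0,\infty)$, so that $A(s_0-)\ge\omega\ge A(s_0+)$. Let $A_1=\omega$ on $(0,s_0)$ and $A_1=A$ on $(s_0,\infty)$. Let $A_2=(A-\omega)_+$ and $V_j=\int s^dA_j\dd s$. Then
\[
\Per(E)\ge\mathcal P_1(A_1)+\int s^d|\mathrm dA_2|\ge J_0(V_1)+d\int_0^{s_0}s^{d-1}A_2\dd s\ge J_0(V_1)+\frac d{s_0}V_2 .
\]
Since $V_1\ge\omega s_0^N/N$, we have $J_0'(V_1)\le d/s_0$. As $V_2>0$ and $J_0$ is strictly concave, $\Per(E)>J_0(V_1+V_2)\ge J_0(\mu(E))$.
\end{proof}

\subsection{A rearrangement inequality}
Let $E^*$ be the centered ball with $\mu(E^*)=\mu(E)$. If $f\ge0$ and $\mu(f>\tau)<\infty$ for all $\tau>0$, let $f^*=\int_0^\infty\mathbf 1_{\{f>\tau\}^*}\dd\tau$.

\begin{proposition}\label{riesz}
For any two such functions $f,g$ and any $t>0$,
\begin{equation}\label{R}
\langle g,P_tf\rangle\le\langle g^*,P_{\kappa^2t}f^*\rangle,\qquad \langle g,\cI_\sigma f\rangle\le\kappa^{-\sigma}\langle g^*,\cI_\sigma f^*\rangle .
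\end{equation}
Suppose the last quantity is finite and positive. In case \emph{(iii)} the second inequality is strict. In case \emph{(i)} with $(\alpha,\beta)\ne(0,0)$ it is strict unless $f=f^*$ and $g=g^*$.
\end{proposition}

\begin{proof}
\emph{Step 1: resolvents.} For nonnegative $f,g\in L^1\cap L^\infty$ with $g=g^*$, write $f\prec g$ if $\int_Ef\dd\mu\le\int_{E^*}g\dd\mu$ for all $E$ of finite measure. Let $f\prec g$ and $h>0$, and put
\[
u=(1+h\cL)^{-1}f,\qquad v=(1+\kappa^2h\cL)^{-1}g .
\]
By Lemma \ref{kernel}(b), $v=v^*$. We claim that $u\prec v$.

Let $u^\#,v^\#,g^\#$ be the nonincreasing rearrangements on $(0,\infty)$, and $U,V,G$ their primitives vanishing at $0$. Let $m(\tau)=\mu(u>\tau)$. Lemma \ref{iso}, the coarea formula and the Cauchy-Schwarz inequality give, for a.e.\ $\tau\in(0,\|u\|_\infty)$,
\begin{equation}\label{coarea}
\kappa^2J(m(\tau))^2\le\Per(\{u>\tau\})^2\le m'(\tau)\,\frac{\mathrm d}{\mathrm d\tau}\int_{\{u>\tau\}}|Du|^2\dd\mu .
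\end{equation}
Testing the equation for $u$ with $(u-\tau)_+$ and differentiating in $\tau$, we get
\[
-h\frac{\mathrm d}{\mathrm d\tau}\int_{\{u>\tau\}}|Du|^2\dd\mu=\int_{\{u>\tau\}}(f-u)\dd\mu\le(G-U)(m(\tau)).
\]
Insert this in \eqref{coarea}, divide by $\kappa^2J^2$ and integrate in $\tau$. For $0<m_1<m_2$ this gives the first of the relations
\[
u^\#(m_1)-u^\#(m_2)\le\int_{m_1}^{m_2}\frac{(G-U)_+}{h\kappa^2J^2}\dd m,\qquad v^\#(m_1)-v^\#(m_2)=\int_{m_1}^{m_2}\frac{G-V}{h\kappa^2J^2}\dd m .
\]
The second comes from integrating the equation for $v$ over centered balls. There is no flux at the origin: since $M>2$, test functions that are constant near the origin lie in the form domain. In particular $G\ge V$.

It follows that $U-V$ is convex on each component of $\{U>V\}$. It vanishes at the left end of such a component, so the component is unbounded and $U-V\to\infty$. This contradicts $u\in L^1$. Hence $U\le V$, as claimed.

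\emph{Step 2: the inequalities.} Iterate Step 1 with $h=t/n$ and let $n\to\infty$. This gives $P_t\mathbf 1_E\prec P_{\kappa^2t}\mathbf 1_{E^*}$, which is the first inequality in \eqref{R} for indicator functions. The layer cake formula gives it in general, and integration in $t$ gives the second.

\emph{Step 3: equality.} Suppose the second inequality is an equality. For almost every pair of superlevel sets $E$ of $f$ and $F$ of $g$, we then have $\langle\mathbf 1_F,P_t\mathbf 1_E\rangle=\langle\mathbf 1_{F^*},P_{\kappa^2t}\mathbf 1_{E^*}\rangle$ for a.e.\ $t$, hence for all $t$ by continuity. Fix such a pair with positive measures, and put
\[
u_t=P_t\mathbf 1_E,\qquad v_t=P_{\kappa^2t}\mathbf 1_{E^*},\qquad w_t=P_{\kappa^2t}\mathbf 1_{F^*} .
\]
By Lemma \ref{kernel}(b), $\partial_sv_t<0$ and $\partial_sw_t<0$. Equality at time $2t$ and \eqref{R} give $\langle w_t,v_t\rangle=\langle\mathbf 1_F,P_tu_t\rangle\le\langle w_t,u_t^*\rangle$, that is,
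\[
\int_0^\infty|\partial_sw_t(r)|\int_{B_r}(v_t-u_t^*)\dd\mu\dd r\le0 .
\]
The inner integral is nonnegative because $u_t\prec v_t$. Hence $u_t^*=v_t$ for every $t>0$.

Differentiating $\|u_t\|_2^2=\|v_t\|_2^2$ in $t$, we obtain
\[
\|Du_t\|_2^2=\kappa^2\|Dv_t\|_2^2=\int_0^{\|v_t\|_\infty}\frac{\kappa^2J(m(\tau))^2}{|m'(\tau)|}\dd\tau,
\]
where $m$ is the common distribution function of $u_t$ and $v_t$. By \eqref{coarea} for $u_t$, almost every superlevel set of $u_t$ gives equality in Lemma \ref{iso}. This is impossible in case (iii). In case (i) with $(\alpha,\beta)\neq(0,0)$ it gives $u_t=v_t$, and $t\to0$ yields $E=E^*$. Thus $f=f^*$, and by symmetry $g=g^*$.
\end{proof}

The function $P_{\kappa^2t}|f|^*$ is largest at $s=0$, where its kernel is a Gaussian. So \eqref{R} and H\"older's inequality give
\begin{equation}\label{ultra}
\|P_tf\|_\infty\le Ct^{-\frac M{2\rho}}\|f\|_\rho,\qquad 1\le\rho<\infty .
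\end{equation}

\subsection{Proof of Theorem \ref{T1}}\label{pfT1}
By \eqref{R},
\begin{equation}\label{KKr}
\cK\le\kappa^{-\sigma}\cK_r,
\end{equation}
and $\kappa\ge\min\{1,a_*/a\}$. It remains to show that $\cK_r<\infty$. Put
\[
A=\frac Mq,\qquad B=\frac M{p'}=M-\sigma-A,\qquad \zeta(\xi)=\min\{e^{A\xi},e^{-B\xi}\}.
\]
The substitutions $\tilde f(\xi)=e^{M\xi/p}f(e^\xi)$ and $\tilde u(\xi)=e^{A\xi}u(e^\xi)$ preserve the $L^p$ and $L^q$ norms up to constant factors. They turn $u=K_0f$ into $\tilde u=\tilde k*\tilde f$ on $\R$, where
\[
\tilde k(\xi)=e^{A\xi}k_0(e^\xi,1)\le C\zeta(\xi)(1+\eta(\xi)).
\]
Since $\gamma>\sigma/M$, we have $\tilde k\in L^{M/(M-\sigma)}(\R)$. Young's inequality completes the proof. \qed

\begin{remark}\label{space}
If $\sigma=2m$ with $m\in\mathbb N$, then $\cI_\sigma(L^p)$ is the completion of $C_0^\infty(\Omega)$ in the norm $\|\cL^mu\|_p$. Indeed, $u=\cI_{2m}\cL^mu$ on the domain of $\cL^m$. If $h\in L^{p'}$ annihilates $\cL^mC_0^\infty(\Omega)$, each spherical harmonic coefficient of $h$ solves an Euler equation, so it is a finite combination of terms $s^b(\ln s)^j$. No nonzero function of this kind lies in $L^{p'}(s^{M-1}\mathrm ds)$. Thus $h=0$, and $\cL^mC_0^\infty(\Omega)$ is dense in $L^p$. For $M>4$ the domain of $\cL$ contains $C_0^\infty(\R^N)$. So for $\sigma=p=2$ our space and constants are those of \cite{DT}.
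\end{remark}

\section{Radial extremal functions}\label{S3}

We call $(f,g)$ a \emph{maximizing pair} if $f,g\ge0$, $\|f\|_p=\|g\|_{q'}=1$ and $\langle g,\cI_\sigma f\rangle=\cK$. A \emph{radial maximizing pair} is defined in the same way with radial $f,g$ and with $\cK_r$. Since $\cI_\sigma$ has a positive kernel, a function at which its norm is attained has one sign. So the extremal functions are the nonzero multiples of $\cI_\sigma f$ for such pairs. For a radial maximizing pair, equality in H\"older's inequality gives
\begin{equation}\label{EL}
u:=K_0f=\cK_r\,g^{q'-1},\qquad v:=K_0g=\cK_r\,f^{p-1}.
\end{equation}

Kalachev and Sadov \cite{KS} proved that if $1<p,q,\rho<\infty$, $\frac1p+\frac1\rho=1+\frac1q$ and $k\in L^\rho(\R)$, then convolution with $k$ attains its norm from $L^p(\R)$ to $L^q(\R)$. By Subsection \ref{pfT1}, radial maximizing pairs therefore exist. We need enough regularity to differentiate \eqref{EL}.

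\begin{lemma}\label{bdd}
Let $u\in L^q$ and $v\in L^{p'}$ be nonnegative and radial, with $u\le C\cM_\sigma(v^{p'-1})$ and $v\le C\cM_\sigma(u^{q-1})$. Then $u$ and $v$ are bounded.
\end{lemma}

\begin{proof}
Let $\tilde u=e^{A\xi}u(e^\xi)$, $\tilde v=e^{B\xi}v(e^\xi)$, $\check\zeta(\xi)=\zeta(-\xi)$ and $z=\max\{\tilde u^{1/A},\tilde v^{1/B}\}$. Since $B(p'-1)=A+\sigma$ and $A(q-1)=B+\sigma$,
\[
\tilde u\le C\zeta*\tilde v^{p'-1}\le C\zeta*z^{A+\sigma},\qquad \tilde v\le C\check\zeta*\tilde u^{q-1}\le C\check\zeta*z^{B+\sigma}.
\]
The middle terms are convolutions of functions in dual Lebesgue spaces. Hence $z$ is bounded and tends to $0$ at $\pm\infty$.

Fix $\delta<1$ with $\delta(A+\sigma)>A$ and $\delta(B+\sigma)>B$. For $\varepsilon>0$ let $\rho=\varepsilon+e^{\delta\xi}$ and $Z=\sup z/\rho<\infty$. From $\rho(\xi')\le\rho(\xi)\max\{1,e^{\delta(\xi'-\xi)}\}$ we get $\zeta*\rho^A\le C\rho^A$, uniformly in $\varepsilon$. The part $\xi'>-T$ of the integral $\zeta*z^{A+\sigma}$ is at most $C_T\min\{1,e^{A\xi}\}\le C_T\rho^A$. Hence
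\[
\tilde u\le\Big(CZ^A\sup_{\xi'\le-T}z(\xi')^\sigma+C_T\Big)\rho^A,
\]
and the same holds for $\tilde v$ with $B$ in place of $A$.

For $T$ large, independent of $\varepsilon$, we get $Z^A\le\frac12Z^A+C_T$ or $Z^B\le\frac12Z^B+C_T$. Letting $\varepsilon\to0$ gives $z\le C\min\{1,e^{\delta\xi}\}$. Therefore $u\le C\int_\R e^{-A\xi}z^{A+\sigma}\dd\xi<\infty$, and similarly for $v$.
\end{proof}

\begin{lemma}\label{reg}
Let $(f,g)$ be a radial maximizing pair. Then $f$ and $g$ are positive, bounded and locally Lipschitz on $(0,\infty)$, and $0<-sf'\le Cf$, $0<-sg'\le Cg$ a.e. Moreover,
\begin{equation}\label{lin}
K_{M-1}|f'|=\cK_r(q'-1)g^{q'-2}|g'|,\qquad K_{M-1}|g'|=\cK_r(p-1)f^{p-2}|f'|,
\end{equation}
and $\langle|g'|,K_{M-1}|f'|\rangle<\infty$.
\end{lemma}

\begin{proof}
Up to constant factors the radial problem does not depend on $a$, so we may assume $a<a_*$. Proposition \ref{riesz} then gives $f=f^*$ and $g=g^*$. By \eqref{EL}, \eqref{mono} and Lemma \ref{bdd}, the functions $u,v,f,g$ are positive and bounded. Since $\cM_\sigma\varphi(s)\le e^M\cM_\sigma\varphi(es)$, we also have
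\begin{equation}\label{doub}
f(s)\le Cf(es),\qquad g(s)\le Cg(es).
\end{equation}
By \eqref{inter}, $u$ and $v$ are locally absolutely continuous with negative derivatives. By \eqref{EL}, so are $f$ and $g$. Differentiating \eqref{inter} now gives \eqref{lin}.

Let $X=s|g'|/g$ and $Y=s|f'|/f$, regarded as functions of $\ln s$. By \eqref{kb},
\[
s|u'(s)|\le C\cM_\sigma(r|f'|)(s)+Cs^\sigma f(s/e)\,(\eta*Y)(\ln s).
\]
The function $\Phi(r)=r^M\max\{s,r\}^{\sigma-M}$ satisfies $\Phi(0)=0$ and $0\le\Phi'\le M\Phi/r$. By Tonelli's theorem,
\[
\cM_\sigma(r|f'|)(s)=\int_0^\infty\Phi|f'|\dd r=\int_0^\infty\Phi'f\dd r\le M\cM_\sigma f(s).
\]
Using \eqref{mono} and \eqref{EL}, we obtain $X\le C(1+\eta*Y)$, and likewise $Y\le C(1+\eta*X)$.

Iteration gives $X+Y\le C_n(1+\eta^{*n}*(X+Y))$. For $n\gamma>1$, the convolution power $\eta^{*n}$ is bounded and compactly supported. By \eqref{doub}, the integrals of $X$ and $Y$ over unit intervals are uniformly bounded. So $X$ and $Y$ are bounded.

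Finally, \eqref{lin} gives $\langle|g'|,K_{M-1}|f'|\rangle\le C\int g^{q'}s^{-2}\dd\mu$. This is finite because $g\in L^{q'}\cap L^\infty$ and $M>2$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Only the assertions for $p=2$ remain. Let $(f,g)$ be a radial maximizing pair. Since $\cI_{2\sigma}=\cI_\sigma\cI_\sigma$, the radial norm of $\cI_{2\sigma}:L^{q'}\to L^q$ is $\cK_r^2$, and $(g,g)$ is a radial maximizing pair for this operator. The order $2\sigma$ and the exponent $q'=\frac{2M}{M+2\sigma}$ satisfy \eqref{H2}. In this proof, $k_\lambda$ and $K_\lambda$ are taken with order $2\sigma$.

For radial $\varphi$ with $\int g^{q'-2}\varphi^2\dd\mu<\infty$, put
\[
Q_g(\varphi)=\cK_r^2(q'-1)\int g^{q'-2}\varphi^2\dd\mu-\langle\varphi,K_{M-1}\varphi\rangle .
\]
By \eqref{lin} and the symmetry of the kernel, for some $c>0$,
\[
Q_g(\varphi)=c\iint k_{M-1}(s,r)\,g'(s)g'(r)\Big(\frac{\varphi(s)}{g'(s)}-\frac{\varphi(r)}{g'(r)}\Big)^2(sr)^{M-1}\dd s\dd r .
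\]
By Lemma \ref{reg}, $g'$ is admissible, and $Q_g$ vanishes exactly on its multiples.

Now use the Kelvin transform $\hat\varphi(s)=s^{-M-2\sigma}\varphi(1/s)$. This involution preserves the $L^{q'}$ norm. It also preserves each form $\langle\varphi,K_\lambda\varphi\rangle$, because $k_\lambda(1/s,1/r)=(sr)^{M-2\sigma}k_\lambda(s,r)$. Hence $(\hat g,\hat g)$ is a radial maximizing pair, and $Q_{\hat g}(\hat\varphi)=Q_g(\varphi)$.

The Kelvin transform of $(\hat g)'$ is thus a negative function on which $Q_g$ vanishes, so it equals $cg'$ with $c>0$. Written out, this is
\[
-(M+2\sigma)sg-s^2g'=cg' .
\]
Therefore $g=C(c+s^2)^{-(M+2\sigma)/2}$, and \eqref{EL} gives \eqref{bubble}. All values of $c$ occur, by dilation.

To find the constant, let $g_0=(1+s^2)^{-(M+2\sigma)/2}$. We know that $K_0g_0=c_0g_0^{q'-1}$ for some $c_0$. The formula for $h_t^0$ gives
\[
k_0(0,r)=\frac{2^{1-2\sigma}\Gamma(\frac M2-\sigma)}{\Gamma(\sigma)\Gamma(\frac M2)}\,r^{2\sigma-M},\qquad\text{so}\qquad c_0=K_0g_0(0)=4^{-\sigma}\frac{\Gamma(\frac M2-\sigma)}{\Gamma(\frac M2+\sigma)}.
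\]
Then
\[
\cK_r^2=\frac{\langle g_0,K_0g_0\rangle}{\|g_0\|_{q'}^2}=c_0\Big(\int(1+s^2)^{-M}\dd\mu\Big)^{-2\sigma/M},
\]
which is \eqref{const}. \qed

\section{Symmetry breaking}\label{S4}

In this section $\beta>\bFS(\alpha)$. By \eqref{FS}, this means $\lambda_1:=(N-1)/a^2<M-1$. Let $\Psi=\sqrt N\,\theta_1$. It has mean $0$ and mean square $1$ on the sphere, and $-\Delta_\theta\Psi=a^2\lambda_1\Psi$.

\begin{proposition}\label{break}
If $\beta>\bFS(\alpha)$, then $\cK>\cK_r$.
\end{proposition}

\begin{proof}
Suppose $\cK=\cK_r$, and let $(f,g)$ be a radial maximizing pair. Let $\varphi$ and $\psi$ equal $|f'|$ and $|g'|$ for $1/n\le s\le n$, and $0$ elsewhere. By Lemma \ref{reg}, $\varphi/f$ and $\psi/g$ are bounded. We may therefore expand
\[
\langle g+\varepsilon\psi\Psi,\cI_\sigma(f+\varepsilon\varphi\Psi)\rangle\le\cK_r\|f+\varepsilon\varphi\Psi\|_p\,\|g+\varepsilon\psi\Psi\|_{q'}
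\]
at $\varepsilon=0$. The terms of order $\varepsilon$ vanish, and those of order $\varepsilon^2$ give
\[
2\langle\psi,K_{\lambda_1}\varphi\rangle\le\cK_r(p-1)\int f^{p-2}\varphi^2\dd\mu+\cK_r(q'-1)\int g^{q'-2}\psi^2\dd\mu .
\]
Let $n\to\infty$. Monotone convergence and Lemma \ref{reg} yield
\[
\langle|g'|,K_{\lambda_1}|f'|\rangle\le\langle|g'|,K_{M-1}|f'|\rangle<\infty .
\]
This is impossible, because $k_{\lambda_1}>k_{M-1}$ off the diagonal and $|f'|,|g'|>0$ a.e.
\end{proof}

\subsection{Proof of Theorem \ref{T3}(ii)}
By Proposition \ref{break}, $\cS<\cS_r$, so no extremal function is radial.

\emph{Existence.} We adapt Lieb's argument \cite{Lieb}. Choose $g_n\ge0$ with $\|g_n\|_{q'}=1$ and $\|\cI_\sigma g_n\|_{p'}\to\cK$, and put
\[
f_n=\big(\cI_\sigma g_n/\|\cI_\sigma g_n\|_{p'}\big)^{p'-1}.
\]
Then $\|f_n\|_p=1$ and $\|\cI_\sigma f_n\|_q\to\cK$. Let $\Theta_n=\sup_tt^{M/(2p)}\|P_tf_n\|_\infty$. Splitting the integral that defines $\cI_\sigma$ at the best value of $t$, as in \cite{He}, gives
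\[
\cI_\sigma f_n\le C\,\Theta_n^{1-p/q}\big(\sup\nolimits_tP_tf_n\big)^{p/q}.
\]
Stein's maximal theorem \cite[Chapter III]{St} gives $\|\sup_tP_tf_n\|_p\le C$. So $\Theta_n$ stays away from $0$, and after dilating $f_n$ and $g_n$ we may assume $\|P_2f_n\|_\infty\ge c>0$. Along a subsequence, $f_n\rightharpoonup f$ in $L^p$ and $g_n\rightharpoonup g$ in $L^{q'}$.

We claim that $f\ne0$. By \eqref{ultra}, $w_n=P_1f_n$ is bounded in $L^p\cap L^\infty$ and converges pointwise to $P_1f$. In the variable $y=s\theta$, the operator $\cL$ is uniformly elliptic on $\{|y|>1\}$, with coefficients bounded together with their derivatives. Also $\mathrm d\mu=a^{M-1}|y|^{M-N}\mathrm dy$. The interior parabolic estimate on unit balls therefore gives
\[
w_n^p\le Cs^{N-M}\int_{1/2}^1\|P_tf_n\|_p^p\dd t\le Cs^{N-M}\qquad\text{for }s\ge2 .
\]
Since $M>N$, the functions $w_n$ are uniformly small at infinity. If $f=0$, it follows that $\|w_n\|_{2p}\to0$. Then $\|P_2f_n\|_\infty\le C\|w_n\|_{2p}\to0$, a contradiction.

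Split the integral defining $\cI_\sigma g_n$ at $t=\delta$. The part $t<\delta$ has $L^{q'}$ norm $O(\delta^{\sigma/2})$. The part $t>\delta$ converges pointwise, by \eqref{ultra} and $q'<M/\sigma$. So $\cI_\sigma g_n\to\cI_\sigma g$ locally in measure, and likewise $\cI_\sigma f_n\to\cI_\sigma f$. Along a subsequence both converge a.e., and then $f_n\to f$ a.e.\ by the definition of $f_n$. With $b=\|f\|_p^p\in(0,1]$, the Brezis-Lieb lemma \cite{BL} gives
\[
\cK^q=\|\cI_\sigma f\|_q^q+\lim_n\|\cI_\sigma(f_n-f)\|_q^q\le\cK^q\big(b^{q/p}+(1-b)^{q/p}\big).
\]
As $q>p$, we get $b=1$ and $\|\cI_\sigma f\|_q=\cK$.

\emph{Axial symmetry.} We use polarization, as in \cite{SW}. Let $(f,g)$ be a maximizing pair and $u=\cI_\sigma f$. Given a unit vector $n$, let $H=\{x\cdot n>0\}$, and let $f_o,g_o,u_o$ be the odd parts under reflection in $\partial H$. On odd functions $P_t$ acts as the Dirichlet semigroup of $H$. So $\cI_\sigma$ acts on them through a positive kernel on $H\times H$.

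Replace $f_o$ and $g_o$ by the odd functions equal to $|f_o|$ and $|g_o|$ in $H$. This only exchanges values at mirror points, so the norms of $f$ and $g$ do not change. By maximality, $g_o(x)f_o(y)\ge0$ for a.e.\ $x,y\in H$. If $g_o=0$, then $f_o=0$, because $\cI_\sigma g=\cK f^{p-1}$. In every case $f_o$, and hence $u_o$, has one sign in $H$.

Let $\mathbf e=\int u\,e^{-s}\theta\dd\mu\in\R^N$. Then $\mathbf e\cdot n=2\int_Hu_o\,e^{-s}\,\theta\cdot n\dd\mu$, so $u_o=0$ whenever $n\perp\mathbf e$. Since $u$ is not radial, $\mathbf e\ne0$. The reflections with $n\perp\mathbf e$ generate the stabilizer of $\mathbf e$ in $O(N)$. \qed

\subsection{Proof of Theorem \ref{T3}(iii)}
Here $M=N$ and $a>1$. Let $\cK_0=\cS_0^{-1/p}$. By \eqref{KKr}, this is the value of $\cK_r$ at $a=1$, so \eqref{scale} gives $\cK_r=\kappa^\sigma\cK_0<\cK_0$. By Proposition \ref{riesz},
\[
\langle g,\cI_\sigma f\rangle<\cK_0\|f\|_p\|g\|_{q'}
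\]
for all nonzero, nonnegative $f\in L^p$ and $g\in L^{q'}$. It remains to show that $\cK\ge\cK_0$.

The operator $\cL$ is the nonnegative Laplace-Beltrami operator of the metric $|x|^{2a-2}\mathrm dx^2$, and $\mu$ is its volume. Fix $x_0$ with $|x_0|=1$. By the short-time asymptotics of the heat kernel $p_t$,
\[
\varepsilon^Np_{\varepsilon^2t}(x_0+\varepsilon y,x_0+\varepsilon z)\to(4\pi t)^{-N/2}e^{-|y-z|^2/(4t)}\qquad\text{as }\varepsilon\to0 .
\]
For nonnegative $f,g\in C_0^\infty(\R^N)$, test with $\varepsilon^{-N/p}f(\frac{x-x_0}\varepsilon)$ and $\varepsilon^{-N/q'}g(\frac{x-x_0}\varepsilon)$. Fatou's lemma gives
\[
\int_{\R^N}g\,(-\Delta)^{-\sigma/2}f\dd x\le\cK\,\|f\|_{L^p(\mathrm dx)}\|g\|_{L^{q'}(\mathrm dx)} .
\]
Hence $\cK_0\le\cK$. \qed

\section{Symmetry results and the gradient form}\label{S5}

\subsection{Proof of Theorem \ref{T3}(i)}
Here $\kappa=1$, so $\cK=\cK_r$ by \eqref{KKr}. This norm is attained by Theorem \ref{T2}. Every maximizing pair satisfies
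\[
\cK=\langle g,\cI_\sigma f\rangle\le\langle g^*,\cI_\sigma f^*\rangle\le\cK .
\]
If $(\alpha,\beta)\ne(0,0)$, Proposition \ref{riesz} gives $f=f^*$, so $\cI_\sigma f$ is radial. \qed

\subsection{Proof of Theorem \ref{T4}}
In this proof, $k_\lambda$ and $K_\lambda$ are taken with order $\sigma-1$.

\emph{The radial problem.} The admissible radial functions are $w(s)=\int_s^\infty f\dd r$ with radial $f\in L^p$, and $\|Dw\|_p=\|f\|_p$. Put
\[
Tf=K_0w=\int_0^\infty(K_0\mathbf 1_{B_r})\,f(r)\dd r .
\]
The kernel of $T$ with respect to $r^{M-1}\mathrm dr$ is homogeneous of degree $\sigma-M$. By \eqref{mono}, it is comparable to $r\max\{s,r\}^{\sigma-1-M}$, which is at most $\max\{s,r\}^{\sigma-M}$. As in Subsection \ref{pfT1}, $T$ is a convolution in $\ln s$ with a positive kernel bounded by $C\zeta$. So its norm $\cK'=(\cS_r')^{-1/p}$ from $L^p$ to $L^q$ is finite, and it is attained by \cite{KS}.

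We obtain positive radial $f,g$ with $\|f\|_p=\|g\|_{q'}=1$ and
\begin{equation}\label{EL2}
u:=Tf=\cK'g^{q'-1},\qquad v:=T^*g=s^{1-M}\int_0^s(K_0g)\,r^{M-1}\dd r=\cK'f^{p-1}.
\end{equation}
By Lemma \ref{bdd}, $f$ and $g$ are bounded. Hence $s^{-2}f^p$ and $s^{-2}g^{q'}$ belong to $L^1(\mu)$.

By \eqref{inter}, $-u'=K_{M-1}f$, so $g$ and $K_0g$ are nonincreasing. Thus $v/s$ is nonincreasing, while $s^{M-1}v$ is nondecreasing. It follows that $f(r)$ and $f(s)$ are comparable when $|\ln(s/r)|<1$. Now \eqref{kb} gives $s|u'|\le C\cM_{\sigma-1}(rf)\le Cu$, and therefore
\begin{equation}\label{fin}
\langle|g'|,K_{M-1}f\rangle=\cK'(q'-1)\int g^{q'-2}g'^2\dd\mu<\infty .
\end{equation}
Differentiating $v'+\frac{M-1}sv=K_0g$ with the help of \eqref{inter}, we also get
\begin{equation}\label{veq}
-v''-\frac{M-1}sv'+\frac{M-1}{s^2}v=K_{M-1}|g'| .
\end{equation}

\emph{Symmetry.} Lemma \ref{iso} and the coarea formula give the P\'olya-Szeg\H{o} inequality $\kappa\|D|w|^*\|_p\le\|Dw\|_p$ in the usual way. Together with \eqref{R}, it yields
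\[
\|\cI_{\sigma-1}w\|_q\le\|\cI_{\sigma-1}|w|\|_q\le\kappa^{1-\sigma}\|\cI_{\sigma-1}|w|^*\|_q\le\kappa^{-\sigma}\cK'\|Dw\|_p .
\]
So $\cS'>0$, and $\cS'=\cS_r'$ is attained when $\beta\le\bFS(\alpha)$. For an extremal in that case, equality in the first step shows that $w$ has one sign. If $(\alpha,\beta)\ne(0,0)$, equality in the second step and Proposition \ref{riesz} show that $|w|=|w|^*$.

\emph{Symmetry breaking.} Let $\beta>\bFS(\alpha)$ and suppose $\cS'=\cS_r'$. Let $f,g$ be as in \eqref{EL2}, and take $\chi\in C_0^\infty(0,\infty)$ with $0\le\chi\le1$. Perturb $w=\int_s^\infty f\dd r$ by $\varepsilon\varphi\Psi$ and $g$ by $\varepsilon\psi\Psi$, where $\varphi=\chi f$ and $\psi=\chi|g'|$. As in Proposition \ref{break}, the terms of order $\varepsilon^2$ give
\[
2\langle\psi,K_{\lambda_1}\varphi\rangle\le\cK'\int f^{p-2}\Big((p-1)\varphi'^2+\lambda_1\frac{\varphi^2}{s^2}\Big)\dd\mu+\cK'(q'-1)\int g^{q'-2}\psi^2\dd\mu .
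\]
Test \eqref{veq} with $\chi^2f$. Using $\varphi'^2=f'(\chi^2f)'+\chi'^2f^2$, the inequality $\lambda_1<M-1$, and \eqref{fin}, we find that the right-hand side is at most
\[
2\langle|g'|,K_{M-1}f\rangle+\cK'(p-1)\int f^p\chi'^2\dd\mu .
\]
Choose $\chi=1$ on $[1/n,n]$ with $|\chi'|\le C/s$, and let $n\to\infty$. The last integral tends to $0$ by dominated convergence. By Fatou's lemma,
\[
\langle|g'|,K_{\lambda_1}f\rangle\le\langle|g'|,K_{M-1}f\rangle<\infty,
\]
which contradicts Lemma \ref{kernel}(a). \qed

\end{document}
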